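\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}
\allowdisplaybreaks
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\brak}[1]{\langle #1\rangle}
\newcommand{\vv}{\langle v\rangle}
\newcommand{\ka}{\mathsf a}
\newcommand{\bJ}{\mathbf J}
\newcommand{\Ma}{\mathrm{Ma}}
\newcommand{\cN}{\mathcal N}
\newcommand{\cS}{\mathcal S}
\newcommand{\cR}{\mathcal R}
\newcommand{\cU}{\mathcal U}
\newcommand{\cX}{\mathcal X}
\newcommand{\one}{\mathbf 1}

\title[Smooth shock profiles of arbitrary strength]{Smooth shock profiles of arbitrary strength for the Landau-Fermi-Dirac equation with Coulomb potential}
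\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every compressive shock in an ideal Fermi gas at positive temperature is resolved by a smooth traveling wave of the Landau-Fermi-Dirac equation with Coulomb potential. There is no restriction on the Mach number, on the degeneracy of the gas, or on the positive quantum parameter. The profile is Schwartz class in velocity, and approaches its end states faster than any power of the distance. The main step is a bound on the velocity moments of steady flows in a slab that does not depend on the thickness of the slab. It holds even though Pauli blocking switches off the friction on saturated parts of the distribution.
\end{abstract}
\maketitle

\section{Introduction}

We consider the spatially inhomogeneous Landau-Fermi-Dirac equation with Coulomb potential,
\begin{equation}\label{LFD}
\partial_t f+v\cdot\nabla_{\mathbf x}f=Q_\eps(f):=\mathrm{div}_v\int_{\R^3}\ka(v-w)\big[f_*(1-\eps f_*)\nabla f-f(1-\eps f)\nabla f_*\big]\,dw,
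\end{equation}
where $f_*=f(w)$, $\nabla f_*=(\nabla f)(w)$, and
\[
\ka(z)=\frac{\Pi(z)}{8\pi|z|},\qquad \Pi(z)=Id-\frac{z\otimes z}{|z|^2}.
\]
It describes charged fermions that interact through grazing collisions, and its solutions obey the Pauli bound $0\le f\le1/\eps$. In its own frame, a planar traveling wave of \eqref{LFD} depends on one space variable $x\in\R$. Replacing $f(x,v)$ by $\eps f(\eps x,v)$, we may take $\eps=1$. We are thus led to
\begin{equation}\label{steady}
v_1\partial_xf=Q(f)=\mathrm{div}_v\big(A[g]\nabla f-g\nabla a[f]\big),\qquad g:=f(1-f),
\end{equation}
with $A[g]=\ka*g$ and $a[f]=\frac1{4\pi|\cdot|}*f$. Recall that $\mathrm{div}A[g]=\nabla a[g]$ and $-\Delta a[f]=f$.

We look for solutions that are invariant under rotations of $v$ about the $v_1$-axis. The relevant collision invariants are then $\Psi(v)=(1,v_1,|v|^2)$, and the fluxes of mass, momentum and energy,
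\[
\bJ[f]:=\int_{\R^3}v_1\Psi f\,dv,
\]
do not depend on $x$. The H-theorem concerns the entropy flux
\[
\Sigma[f]:=\int_{\R^3}v_1s(f)\,dv,\qquad s(f):=-f\log f-(1-f)\log(1-f).
\]
It states that $\frac d{dx}\Sigma[f]=D[f]\ge0$, where
\begin{equation}\label{defD}
D[f]:=\frac12\iint\frac{q\cdot\ka(v-w)q}{gg_*}\,dv\,dw,\qquad q:=g_*\nabla f-g\nabla f_*.
\end{equation}
The dissipation $D$ vanishes on the Fermi-Dirac distributions
\[
M_\alpha(v)=\frac1{1+e^{-\alpha\cdot\Psi(v)}},\qquad \alpha\in\R^2\times(-\infty,0).
\]
Each of them is determined by its density $\rho$, its mean velocity $ue_1$ and its pressure $p=\frac13\int|v-ue_1|^2M_\alpha$. Its fluxes are those of a monatomic gas with sound speed $c=(5p/3\rho)^{1/2}$:
\[
\bJ[M_\alpha]=(\rho u,\ \rho u^2+p,\ \rho u^3+5pu).
\]
Fix a distribution $M_-=M_{\alpha_-}$ with Mach number $\Ma=u_-/c_->1$, and write $\bJ=(J,P,E)=\bJ[M_-]$. The Rankine-Hugoniot conditions $\bJ[M]=\bJ$ reduce to $4Ju^2-5Pu+E=0$. So they have at most one solution $M_+\ne M_-$, which is given by
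\begin{equation}\label{RH}
\frac{\rho_+}{\rho_-}=\frac{u_-}{u_+}=\frac{4\Ma^2}{\Ma^2+3},\qquad \frac{p_+}{p_-}=\frac{5\Ma^2-1}4,\qquad \frac{u_+^2}{c_+^2}=\frac{\Ma^2+3}{5\Ma^2-1}<1.
\end{equation}
A \emph{shock profile} is a solution to \eqref{steady} that tends to $M_\pm$ as $x\to\pm\infty$.

Golding, Gualdani and Zamponi \cite{GGZ} showed that the Pauli bound yields global smooth solutions for large data in the homogeneous case. Their work preceded the corresponding theorem of Guillen and Silvestre \cite{GS} for $\eps=0$. For the inhomogeneous equation, Sampaio \cite{Sam} constructed weak solutions, and Golding and Henderson \cite{GH} recently obtained global smooth ones. The velocity decay estimate in \cite{GH} deteriorates exponentially in time, so it gives no information on states that stay far from equilibrium forever. Shock waves are the basic example of such states.

\subsection{Main Results} The first result is that all shocks have a smooth profile.

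\begin{theorem}\label{thm_main}
Let $M_-$ be any Fermi-Dirac distribution with $\Ma>1$. Then there is a Fermi-Dirac distribution $M_+$ satisfying \eqref{RH}, and a solution $f\in C^\infty(\R\times\R^3)$ to \eqref{steady} with $0<f<1$, such that
\[
f(x,\cdot)\to M_\pm\quad\text{in the Schwartz space, as }x\to\pm\infty.
\]
Moreover, $\vv^m\partial^\gamma_{x,v}f$ is bounded for all $m$ and $\gamma$, and the entropy flux is nondecreasing from $\Sigma[M_-]$ to $\Sigma[M_+]>\Sigma[M_-]$.
\end{theorem}

Scaling and Galilean invariance give the same conclusion for every quantum parameter and every shock speed:

\begin{corollary}
Fix $\eps>0$ and $\sigma\in\R$. Every Fermi-Dirac distribution of \eqref{LFD} with $u_--\sigma>c_-$ is the upstream state of a smooth traveling wave $f(x_1-\sigma t,v)$. The functions $f((x_1-\sigma t)/\kappa,v)$ solve \eqref{LFD} with $Q_\eps/\kappa$ in place of $Q_\eps$, and converge as $\kappa\to0$ to the corresponding shock of the Euler equations.
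\end{corollary}

For the Navier-Stokes equations, profiles of any strength go back to Gilbarg \cite{Gil}. For the Boltzmann equation, profiles with $\Ma$ close to $1$ were constructed in \cite{NT,CN,LY,MZ}, and more recently without angular cutoff \cite{Wyn} and for mixtures \cite{DLZ}. The closest work to ours is that of Albritton, Bedrossian and Novack \cite{ABN}, who constructed small-amplitude profiles for the classical Landau-Coulomb equation and single out large shocks as a long-term goal of the theory. All these constructions are perturbative. Large profiles are known for simplified models, such as the Broadwell system \cite{Caf} and kinetic models of scalar conservation laws \cite{Gol,BCS}. We are not aware of a published construction of large profiles for a Boltzmann or Landau collision operator, or of profiles of any amplitude for \eqref{LFD}.

The proof has a topological part and an analytic part. In the first, we solve a discretized problem in a long slab, and let the inflow data be selected by feedback. The left inflow fixes the fluxes. The right inflow pins the entropy flux in the middle of the slab at a value slightly above $\Sigma[M_-]$. This argument of Poincar\'e-Miranda type works because a supersonic state is a strict local minimum of the potential that Mock \cite{Moc} used for viscous profiles. The use of the momentum and entropy fluxes as a priori bounds is familiar from the work of Arkeryd and Nouri \cite{AN} on the Boltzmann equation in a slab.

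The second part is a moment bound that is uniform in the thickness of the slab. It faces three obstacles.
\begin{itemize}
\item The conservation laws control only $\int v_1^2f$. They leave room for a large mass with high speed and small $v_1$. We exclude it by an inequality of Povzner type \cite{Pov}, with a weight that is strongly concave across the plane $v_1=0$.
\item A particle with speed $|v|$ has mean free path of order $|v|^4$. Our weights therefore decay in $x$ on a length scale that depends on $v$.
\item The friction in \eqref{steady} acts on $f(1-f)$, not on $f$. It does not slow down the saturated part of the tail, and the Povzner inequality has an error term there. We control this term by the entropy dissipation, in the spirit of Desvillettes \cite{Des}. The gain comes from the anisotropy of $A[g]$.
\end{itemize}
Once the moments are bounded, the Pauli bound plays the same role as in \cite{GGZ,GH} and gives smoothness.

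The second result is a rate of convergence to the end states.

\begin{theorem}\label{thm_decay}
The profile of Theorem \ref{thm_main} satisfies, for all $m\ge0$ and all multi-indices $\gamma$,
\[
|\partial^\gamma_{x,v}(f-M_\pm)(x,v)|\le C_{m,\gamma}\brak{x}^{-m}\vv^{-m}\qquad\text{for }\pm x\ge0.
\]
\end{theorem}

The proof compares the distance of the entropy flux from its limit with the dissipation. It uses the logarithmic Sobolev inequality \cite{Gro} and the change of unknown $f\mapsto f/(1-f)$ of Borsoni \cite{Bor}.

We do not prove uniqueness or stability of the profiles. Our bounds are not uniform as $\eps\to0$, and they do not cover an upstream gas at zero temperature.

\subsection{Notations}
\begin{itemize}
\item $A\lesssim B$ means $A\le CB$, and $A\simeq B$ means $A\lesssim B\lesssim A$. The dependence of the constants is stated in each section.
\item $\nabla$, $D^2$ and $\Delta$ act on $v$. Integrals without a domain are over $\R^3$ or $\R^3\times\R^3$. In double integrals, $z=v-w$.
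\item We write $v=(v_1,v_\perp)$, $\mu=v_1/|v|$, $\vv=(1+|v|^2)^{1/2}$ and $\|f\|_{L^2_m}^2=\int\vv^mf^2$. \emph{Axisymmetric} means invariant under rotations of $v_\perp$.
\item Always $g=f(1-f)$, $\rho_f=\int f$ and $\rho_g=\int g$. Quotients by $g$ are set to zero where $g=0$; there $\nabla f=0$ almost everywhere.
\item The letter $V$ denotes a dyadic number in $\{1,2,4,\dots\}$.
\end{itemize}

Sections \ref{sec_coeff} and \ref{sec_tail} contain estimates on functions of $v$ alone. Section \ref{sec_ex} constructs a weak solution, and Section \ref{sec_reg} shows that it is smooth. Theorems \ref{thm_main} and \ref{thm_decay} are proved in Section \ref{sec_inf}.

\section{Coefficient Bounds}\label{sec_coeff}

The first two lemmas are standard.

\begin{lemma}[Lower bound on $A$]\label{lem_A}
If $0\le g\le1$ and $\int_{B_{R_0}}g\ge1/R_0$, then
\[
e\cdot A[g](v)e\gtrsim_{R_0}\vv^{-3}\big(|e|^2+|e\times v|^2\big)\qquad\text{for all }e,v\in\R^3.
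\]
\end{lemma}
\begin{proof}
Let $|e|=1$. Then $e\cdot A[g]e\gtrsim\vv^{-3}\int_{B_{R_0}}g_*|e\times z|^2dw$, and $|e\times z|$ is the distance from $w$ to the line $v+\R e$. The points of $B_{R_0}$ within distance $t$ of a line have measure $\lesssim t^2$, so the integral is $\gtrsim1$. If $|e\times v|\ge2R_0$, then also $|e\times z|\ge|e\times v|/2$.
\end{proof}

For $\eta>0$, set $h_\eta(f)=\log\frac{f+\eta}{1-f+\eta}$ and $s_\eta(f)=-\int_0^fh_\eta$. As $\eta\downarrow0$, the derivative $h_\eta'$ increases to $1/g$. Hence $s_\eta$ is concave, $|h_\eta|\le|h_0|$, $|s_\eta(f)|\lesssim f^{3/4}$ and $s_\eta\to s$.

\begin{lemma}[Entropy dissipation]\label{lem_D}
If $f\in H^1\cap L^1$ and $0\le f\le1$, then
\[
\lim_{\eta\to0}\int\big(A[g]\nabla f-g\nabla a[f]\big)\cdot\nabla h_\eta(f)=\int\frac{\nabla f\cdot A[g]\nabla f}g-\int f^2,
\]
and the right-hand side equals $D[f]$ whenever it is finite.
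\end{lemma}
\begin{proof}
The diffusion term converges monotonically. The drift term equals $\int fB_\eta(f)$, where $B_\eta(f)=\int_0^ft(1-t)h_\eta'(t)\,dt$ increases to $f$. For the last claim, expand \eqref{defD} and use $\iint\nabla f\cdot\ka(z)\nabla f_*=\int f^2$.
\end{proof}

We also record some identities for the equilibria. Let
\[
X(\alpha)=\int v_1\log(1+e^{\alpha\cdot\Psi}),\qquad G(\alpha)=X(\alpha)-\alpha\cdot\bJ,
\]
so that $\nabla G(\alpha)=\bJ[M_\alpha]-\bJ$. With the relative entropy density $H(f|M)=f\log\frac fM+(1-f)\log\frac{1-f}{1-M}\ge0$, one has
\begin{equation}\label{legendre}
\Sigma[f]=X(\alpha)-\alpha\cdot\bJ[f]-\int v_1H(f|M_\alpha).
\end{equation}
In particular, $\Sigma_-:=\Sigma[M_-]=G(\alpha_-)$. Note that $\Sigma_-=u_-\int s(M_-)>0$.

\begin{lemma}\label{lem_G}
The Hessian of $G$ is positive definite at $\alpha$ if $u>c$, and is invertible if $0<u<c$.
\end{lemma}
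\begin{proof}
The Hessian is the form $\int v_1\varphi^2M_\alpha(1-M_\alpha)$ on the span of $\Psi$. Let $\zeta=v-ue_1$, and use the scalar product of $L^2(M_\alpha(1-M_\alpha)dv)$. For $\varphi=\varphi_0+b\zeta_1$ with $\varphi_0\in\mathrm{span}(1,|\zeta|^2)$, the form equals $u\|\varphi\|^2+\frac23b(|\zeta|^2,\varphi_0)$. Its eigenvalues are $u$ and $u\pm\||\zeta|^2\|/(3\|\zeta_1\|)$. From $\nabla M_\alpha=2\alpha_3\zeta M_\alpha(1-M_\alpha)$ we get $\|\zeta_1\|^2=\rho/(2|\alpha_3|)$ and $\||\zeta|^2\|^2=15p/(2|\alpha_3|)$. So the eigenvalues are $u$ and $u\pm c$.
\end{proof}

We now introduce the weights. For $k\ge4$, $y\ge0$ and $|\theta|\le1$, let
\begin{equation}\label{weights}
\Phi(r)=\frac{r^k}{(1+y\brak{r}^{-33/8})^2},\qquad W(r)=\frac{\Phi(r)}{r^3},\qquad\psi(v)=\Phi(|v|)\big(10-|\mu|^{3/2}+\theta\mu\big).
\end{equation}
We write $\Phi(v)$ and $W(v)$ for $\Phi(|v|)$ and $W(|v|)$. All constants below are independent of $y$ and $\theta$. We have $4\le r\Phi'/\Phi\le k+9$ and $r^2|\Phi''|\lesssim\Phi$. Therefore $v\cdot\nabla\psi\ge32\Phi$, $|\nabla\psi|\lesssim\Phi/|v|$, and
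\begin{equation}\label{hess}
D^2\psi=-\frac34|\mu|^{-1/2}\frac{\Phi}{|v|^2}\,e_1\otimes e_1+\mathsf R,\qquad|\mathsf R|\lesssim\frac\Phi{|v|^2}.
\end{equation}
If $0\le f\le1$ has finite moments of all orders, integration by parts gives
\begin{equation}\label{weakK}
\int Q(f)\psi=\frac1{8\pi}\iint fg_*K,\qquad K(v,w):=\frac{\Pi(z):D^2\psi(v)}{|z|}-\frac{2z\cdot(\nabla\psi(v)-\nabla\psi(w))}{|z|^3}.
\end{equation}
A bar will denote the average over rotations of $w_\perp$.

\begin{lemma}[Bounds on $K$]\label{lem_K}
There are $\Lambda\ge2$ and $\mu_0\in(0,\frac12]$, depending only on $k$, such that the following holds with $\cN:=\{v:|\mu|>\mu_0\}$:
\begin{enumerate}
\item[(i)] $K\le-50W(w)$ if $|w|\ge\Lambda|v|$;
\item[(ii)] $K\le6W(v)$ if $|w|\le|v|/\Lambda$;
\item[(iii)] $K\lesssim|v|W(v)/|z|$ if $|w|\le\Lambda|v|$ and $v\in\cN$;
\item[(iv)] $\overline K\le-W(v)$ if $|w|\le\Lambda|v|$ and $v\notin\cN$.
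\end{enumerate}
\end{lemma}
\begin{proof}
The singular term in \eqref{hess} contributes a nonpositive amount to $\Pi(z):D^2\psi(v)$. We drop it in (i) and (ii). In case (i), $\Phi(v)\le(|v|/|w|)^4\Phi(w)$, so
\[
K\le-\frac{2w\cdot\nabla\psi(w)}{|w|^3}+\frac C\Lambda W(w)\le\Big(\frac C\Lambda-64\Big)W(w).
\]
In case (ii), we may replace $z$ by $v$ and omit $\nabla\psi(w)$, at the cost of $CW(v)/\Lambda$. We have $|v|^2\Pi(v):D^2\psi-2v\cdot\nabla\psi=\Delta_{S^2}\psi$, and $\Delta_{S^2}$ acts on functions of $\mu$ as $(1-\mu^2)\partial_\mu^2-2\mu\partial_\mu$. The term $(1-\mu^2)\partial_\mu^2\psi$ is exactly the one we dropped. Hence
\[
K\le\big(3|\mu|^{3/2}-2\theta\mu+C/\Lambda\big)W(v).
\]
We fix $\Lambda$ so that (i) and (ii) hold.

Now let $|w|\le\Lambda|v|$, and put $\kappa=|\mu|^{-1/2}$ and $\sigma=z_1/|z|$. We integrate \eqref{hess} along the segment from $v$ to $w$. The functions $\Phi/r^2$ and $\Phi/r^{3/2}$ are increasing, and $\int_0^1|v_1-tz_1|^{-1/2}dt\lesssim\max(|v_1|,|z_1|)^{-1/2}$. This gives
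\begin{equation}\label{Kmid}
K\le\frac{|v|W(v)}{|z|}\Big[C-\frac34\kappa(1-\sigma^2)+C\sigma^2\min\Big(\kappa,\frac{|v|^{1/2}}{|z_1|^{1/2}}\Big)\Big],
\end{equation}
which implies (iii) for any $\mu_0$.

For (iv), assume $|\mu|\le\frac12$, so that $|v_\perp|\ge|v|/2$. For half of the rotations of $w_\perp$ we have $|z_\perp|\ge|v_\perp|$. Thus $\overline{(1-\sigma^2)/|z|}\gtrsim1/|v|$. Let $\eta>0$ be small. If $|z_1|\ge\eta|v|$, then \eqref{Kmid} gives
\[
\overline K\le(C\eta^{-3/2}-c\kappa)W(v).
\]
If $|z_1|\le\eta|v|$, we claim that
\begin{equation}\label{ring}
\overline{\sigma^2/|z|}\lesssim|\log\eta|^{-1}\;\overline{1/|z|}.
\end{equation}
When $|w_\perp|\le|v_\perp|/2$ this is clear, since $\sigma^2\le16\eta^2$. Otherwise, let $\phi\in[-\pi,\pi]$ be the angle between $v_\perp$ and $w_\perp$, and let $d^2=z_1^2+(|v_\perp|-|w_\perp|)^2$. Then $|z|\simeq d+|v||\phi|$, and so
\[
\overline{\sigma^2/|z|}\lesssim\frac{z_1^2}{d^2|v|},\qquad\overline{1/|z|}\gtrsim\frac1{|v|}\log\Big(1+\frac{|v|}d\Big).
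\]
The ratio is $\lesssim\eta$ if $d\ge\eta^{1/2}|v|$, and $\lesssim|\log\eta|^{-1}$ if not. This proves \eqref{ring}. Fixing $\eta$ small, we obtain $\overline K\le|v|W(v)\,\overline{1/|z|}\,(C-\kappa/2)$ when $|z_1|\le\eta|v|$. In both cases (iv) follows once $\kappa$ is large, that is, once $\mu_0$ is small.
\end{proof}

\section{The collision operator at large velocities}\label{sec_tail}

Fix $C_0\ge1$. We call $f\in H^1(\R^3)$ \emph{admissible} if it is axisymmetric, $0\le f\le1$, all its moments are finite, $D=D[f]<\infty$, and
\begin{equation}\label{adm}
\int v_1^2f\le C_0,\qquad\int|v_1|f\ge\frac1{C_0},\qquad\int|v_1|s(f)\ge\frac1{C_0}.
\end{equation}
No upper bound on the mass or the energy is assumed. In this section $f$ is admissible, and constants depend only on $C_0$ and $k$. The saturated part of the cone $\cN$ is measured by
\[
\cS:=\{v\in\cN:f(v)>1/2\},\qquad S_V:=|\cS\cap\{V\le|v|<2V\}|.
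\]
With $m_4[f]:=\int v_1^2|v|^3f$, Chebyshev's inequality gives
\begin{equation}\label{cheb}
S_V\lesssim\min\big(V^{-2},\,m_4[f]V^{-5}\big).
\end{equation}
Our goal is the following inequality.

\begin{proposition}\label{prop_key}
Let $\psi$ be as in \eqref{weights}. Then
\[
\int Q(f)\psi\le-c\int fW\vv^{-1/8}+C\Phi(1)+C\mathcal E,
\]
where one may take $\mathcal E=\Phi(1)\sum_VV^{k+8}S_V$. If $k=4$, one may also take $\mathcal E=(1+m_4[f])^{9/10}D[f]$.
\end{proposition}

\begin{lemma}\label{lem_elem}
We have $\rho_f\gtrsim1$, and $\int_{B_\ell(v_0)}f\lesssim\ell^{4/3}$ for all $\ell\ge1$ and $v_0\in\R^3$. Moreover,
\begin{equation}\label{nonsat}
\int|v_1|\,g\log(2+|v|)\gtrsim1,\qquad\int g\log^2(2+|v|)\gtrsim1.
\end{equation}
\end{lemma}
\begin{proof}
The first bound follows from \eqref{adm} and the Cauchy-Schwarz inequality. For the second, split the ball at $|v_1|=t$ to get $C\ell^2t+C_0t^{-2}$, and take $t=\ell^{-2/3}$.

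For any $t\in(0,1)$ we have $s(f)\lesssim g\log(e/g)\le(g+t)\log(e/t)$. Take $t=\eta\vv^{-6}$, with $\eta$ so small that the term $t\log(e/t)$ accounts for less than half of the last bound in \eqref{adm}. This gives the first inequality in \eqref{nonsat}. The second follows by Cauchy-Schwarz.
\end{proof}

\begin{lemma}[Povzner inequality]\label{lem_pov}
Let $\Gamma(v):=\int g_*(1+|w|/|v|)\,dw$. There is $V_*\ge2$ such that
\begin{equation}\label{pov}
\int Q(f)\psi\le-c\int_{|v|\ge V_*}fW\Gamma+C\int_\cS W(v)\int_{|w|\le\Lambda|v|}g_*\,dw\,dv+C\Phi(1).
\end{equation}
\end{lemma}
\begin{proof}
Call $\mathcal I$ the integral over $\cS$ in \eqref{pov}. Since $g$ is axisymmetric, \eqref{weakK} and Lemma \ref{lem_K} give $8\pi\int Q(f)\psi\le-50I_1-I_2+6I_3+CI_4$, where
\begin{align*}
I_1&=\iint_{|w|\ge\Lambda|v|}fg_*W(w),&I_2&=\iint_{v\notin\cN,\ |w|\le\Lambda|v|}fg_*W(v),\\
I_3&=\iint_{v\in\cN,\ |w|\le|v|/\Lambda}fg_*W(v),&I_4&=\iint_{v\in\cN,\ |v|/\Lambda\le|w|\le\Lambda|v|}fg_*\frac{|v|W(v)}{|z|}.
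\end{align*}
On $\cN\setminus\cS$ we have $fg_*\le2gf_*$. Exchanging $v$ and $w$, we find $I_3\le2I_1+\mathcal I$.

Fix $w$. Every $v$ appears in $I_1$ or $I_2$, with a weight $\gtrsim W(w)$, except those $v\in\cN$ with $|v|>|w|/\Lambda$. The mass of the latter is $\lesssim|w|^{-2}$, which is at most $\rho_f/2$ for large $|w|$. So for $V_*$ large,
\begin{equation}\label{friction}
I_1+I_2\gtrsim\rho_f\int_{|w|\ge V_*}g_*W(w).
\end{equation}
For the same exceptional set of $v$, the bound $f\le1$ gives $\int f|z|^{-1}dv\lesssim(|w|^{-2})^{2/3}$. Hence
\[
I_4\le C\int_{|w|\ge V_*}g_*W(w)|w|^{-1/3}+C(V_*)\Phi(1).
\]
Since $\rho_f\gtrsim1$, the integral is absorbed by \eqref{friction} once $V_*$ is large. We have shown that $\int Q(f)\psi\le-c(I_1+I_2)+C\mathcal I+C\Phi(1)$.

It remains to check that $\int_{|v|\ge V_*}fW\Gamma\lesssim I_1+I_2+\mathcal I$. The pairs with $|w|\ge\Lambda|v|$ are controlled by $I_1$, because $W(r)/r$ is nondecreasing. The other pairs are controlled by $I_2$ if $v\notin\cN$, and by $\mathcal I$ if $v\in\cS$. If $v\in\cN\setminus\cS$, we use $f\le2g$, $\rho_g\le\rho_f$ and \eqref{friction}.
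\end{proof}

The error term in \eqref{pov} is the effect of Pauli blocking. To bound it, we first show that a small dissipation forces $g$ to have a core of unit size. We then use the diffusion that this core generates.

\begin{lemma}[Existence of a core]\label{lem_core}
Fix $C_1\ge1$, and let constants depend on it. If $V$ is large and $\int|v|g\le C_1V\rho_g$, then
\[
\rho_g\lesssim1+V^{11/10}D^{1/2}.
\]
If in addition $D\le V^{-7/2}$, then $\int_{B_{R_0}}g\ge1/R_0$ for a constant $R_0$ that does not depend on $V$.
\end{lemma}
\begin{proof}
Let $R=V^{11/10}$ and $Y(z)=|z|^{1/2}\one_{|z|\le R}\,z_1\Pi(z)e_1$. This field is odd and orthogonal to $z$. With $\sigma=z_1/|z|$, we have $\mathrm{div}\,Y=|z|^{1/2}\one_{|z|\le R}(1-3\sigma^2)$. Integrating by parts, and then using Cauchy-Schwarz in \eqref{defD},
\[
2\iint fg_*\,\mathrm{div}\,Y=-\iint q\cdot Y\lesssim D^{1/2}\Big(\iint_{|z|\le R}gg_*|z|^2z_1^2\Big)^{1/2}\lesssim R(D\rho_g)^{1/2}.
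\]
We have $1-3\sigma^2\ge\frac14$ unless $|z|\le2|z_1|$. For fixed $w$, we claim that
\[
\int_{|z|\le2|z_1|}f|z|^{1/2}\,dv\lesssim1+w_1^2.
\]
Indeed, the part $|z|\le4(1+|w_1|)$ is $\lesssim\brak{w_1}^{4/3+1/2}$ by Lemma \ref{lem_elem}. On the rest, $|v_1|\ge|z|/4\ge1$, so $|z|^{1/2}\le2v_1^2$. Consequently,
\begin{equation}\label{virial}
\iint_{|z|\le R}fg_*|z|^{1/2}\lesssim1+\rho_g+R(D\rho_g)^{1/2}.
\end{equation}

Let $\hat g=g\one_{B_{R/2}}$, $\hat\rho=\int\hat g$ and $T=\int\hat g\vv^{1/2}$. By Markov's inequality, $\hat\rho\ge\rho_g/2$ for large $V$. By axisymmetry, the left-hand side of \eqref{virial} is $\gtrsim\hat\rho\int\hat g|v_\perp|^{1/2}$. Also $\int\hat g\brak{v_1}^{1/2}\lesssim1+\hat\rho$. Therefore
\begin{equation}\label{T1}
\hat\rho\,T\lesssim1+\hat\rho^2+R(D\hat\rho)^{1/2}.
\end{equation}
Since $g\le1$, we have $\hat\rho\lesssim T^{6/7}$. If $\hat\rho\ge1$, \eqref{T1} then gives $T\lesssim1+RD^{1/2}$. This proves the first claim.

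Now let $D\le V^{-7/2}$, so that $RD^{1/2}\le1$. The part of $\int g\log^2(2+|v|)$ outside $B_{R/2}$ is $\lesssim V\rho_gR^{-1}\log^2R\lesssim\hat\rho$. So \eqref{nonsat} gives
\[
1\lesssim\int\hat g\vv^{1/6}\le\hat\rho^{2/3}T^{1/3}.
\]
Together with \eqref{T1}, this yields $1\lesssim\hat\rho^2T\lesssim\hat\rho(1+\hat\rho^2)$, that is, $\hat\rho\gtrsim1$. Then \eqref{T1} gives $T\lesssim\hat\rho\lesssim T^{6/7}$, so $T\lesssim1$. The second claim follows from Markov's inequality.
\end{proof}

\begin{lemma}[Size of the saturated set]\label{lem_sat}
If $\int_{B_{R_0}}g\ge1/R_0$, then for large $V$,
\[
S_V\lesssim_{R_0}V^{5/3}S_V^{2/3}D+V^{-2/3}\int_{V/2\le|v|\le4V}f.
\]
\end{lemma}
\begin{proof}
Let $0\le\chi\le1$ be a smooth cutoff, equal to $1$ on $B_{R_0}$ and supported in $B_{2R_0}$. Put $A_\chi=A[\chi g]$. Then
\[
\int\chi_*\ka(z)q\,dw=A_\chi\nabla f-gb,\qquad b:=\int f_*\big(\chi_*\,\mathrm{div}\,\ka(z)-\ka(z)\nabla\chi_*\big)\,dw.
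\]
Let $|v|\simeq V$. For $w\in B_{2R_0}$ we have $|\ka(z)e|\lesssim V^{-2}(|e|+|e\times v|)$ and $|\mathrm{div}\,\ka(z)|\lesssim V^{-2}$. By Lemma \ref{lem_A}, it follows that $|e\cdot b|^2\lesssim V^{-1}e\cdot A_\chi e$. By Cauchy-Schwarz,
\[
|e\cdot(A_\chi\nabla f-gb)|^2\le g\,(e\cdot A_\chi e)\,\mathsf d(v),\qquad\mathsf d(v):=\int\frac{q\cdot\ka(z)q}{gg_*}\,dw,
\]
and $\int\mathsf d=2D$. Taking $e=\nabla f$ and using Lemma \ref{lem_A} again,
\begin{equation}\label{aniso}
V^{-1}|\Pi(v)\nabla f|^2+V^{-3}|\partial_rf|^2\lesssim\nabla f\cdot A_\chi\nabla f\lesssim\mathsf d+V^{-1}f.
\end{equation}

Let $\chi_V$ be a cutoff with $|\nabla\chi_V|\lesssim1/V$, equal to $1$ on $\cN\cap\{V\le|v|\le2V\}$ and supported in $\{|\mu|\ge\mu_0/2,\ V/2\le|v|\le4V\}$. Set
\[
U=\chi_V(f-\tfrac14)_+,\qquad Z=D+V^{-1}\int_{V/2\le|v|\le4V}f.
\]
By \eqref{aniso}, $\|\Pi(v)\nabla U\|_{L^2}^2\lesssim VZ$ and $\|\partial_rU\|_{L^2}^2\lesssim V^3Z$. On each half of the support of $\chi_V$, the coordinates $(|v|,Vv_\perp/|v|)$ are bi-Lipschitz, uniformly in $V$. In these coordinates we apply the Sobolev inequality in its product form, $\|U\|_{L^6}\lesssim\prod_i\|\partial_iU\|_{L^2}^{1/3}$. We get
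\[
S_V^{1/3}\lesssim\|U\|_{L^6}^2\lesssim(VZ)^{2/3}(V^3Z)^{1/3}=V^{5/3}Z.
\]
Multiply by $S_V^{2/3}$, and use $S_V\lesssim V^{-2}$ in the term without $D$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop_key}]
For $|v|\ge2$ we have $\log^2(2+|w|)\lesssim|v|^{1/8}(1+|w|/|v|)$. So \eqref{nonsat} gives $\Gamma(v)\gtrsim\vv^{-1/8}$. Since $\int_{|v|\le V_*}fW\lesssim\Phi(1)$, one third of the negative term in \eqref{pov} provides the negative term in the statement.

It remains to bound the integral over $\cS$. Any bounded range of $|v|$ contributes $\lesssim\Phi(1)$. Let $\mathcal I_V$ be the contribution of $V\le|v|<2V$. By Lemma \ref{lem_elem}, $\mathcal I_V\lesssim\Phi(1)V^{k+6}V^{4/3}S_V$, which gives the first choice of $\mathcal E$.

Now let $k=4$, so that $W(V)\le V$. Let $V$ be large, and note that $\mathcal I_V\lesssim W(V)\rho_gS_V$. We distinguish three cases.

\emph{Case 1: $\int|v|g>C_1V\rho_g$.} Then $\Gamma\ge C_1\rho_g/2$ on the shell. We fix $C_1$ so large that these terms are absorbed by the second third of the negative term in \eqref{pov}.

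\emph{Case 2: $\int|v|g\le C_1V\rho_g$ and $D>V^{-7/2}$.} Lemma \ref{lem_core} gives $\rho_g\lesssim V^{7/2}D$. By \eqref{cheb}, $S_V\lesssim m_4^{9/10}V^{-47/10}$. Hence $\mathcal I_V\lesssim V^{-1/5}m_4^{9/10}D$.

\emph{Case 3: $\int|v|g\le C_1V\rho_g$ and $D\le V^{-7/2}$.} By Lemma \ref{lem_core}, $\rho_g\lesssim1$ and Lemma \ref{lem_sat} applies. Using \eqref{cheb} and $\Gamma\ge\rho_g$,
\[
\mathcal I_V\lesssim V^{-2/3}m_4^{2/3}D+V^{-2/3}\int_{V/2\le|v|\le4V}fW\Gamma.
\]
For large $V$, the last terms are absorbed by the remaining third of the negative term.

Summing over $V$ concludes the proof.
\end{proof}

\section{Existence of bounded weak solutions}\label{sec_ex}

From now on, constants depend on $M_-$. By Lemma \ref{lem_G}, there are a closed ball $\cU\subset\R^2\times(-\infty,0)$ centered at $\alpha_-$ and a number $\eta_0>0$ such that
\begin{equation}\label{ball}
G\ge\Sigma_-\ \text{ on }\cU,\qquad G\ge\Sigma_-+2\eta_0\ \text{ on }\partial\cU.
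\end{equation}
If $M_+$ exists, we decrease $\eta_0$ so that $\Sigma_-+\eta_0\ne\Sigma[M_+]$. Let $\beta_\lambda=\alpha_-+(\lambda,0,0)$, and fix $\lambda_0>0$ such that
\begin{equation}\label{lambda0}
\int_{v_1<0}v_1^2M_{\beta_{\lambda_0}}>P+1.
\end{equation}

We discretize $x$ by an upwind scheme, with step $\tau\in(0,1]$ and an even number $N$ of cells. The unknowns are the functions $f_1,\dots,f_N$ of $v$, and the parameters $\alpha\in\cU$ and $\lambda\in[0,\lambda_0]$. The inflow data and the interface values are
\[
f_0=M_\alpha,\qquad f_{N+1}=M_{\beta_\lambda},\qquad F_j=f_j\one_{v_1>0}+f_{j+1}\one_{v_1<0}\quad(0\le j\le N).
\]
For $\delta\in(0,1]$, we consider the system
\begin{equation}\label{scheme}
\frac{v_1(F_j-F_{j-1})}\tau=Q(f_j)+\delta\Delta f_j-\delta\vv^{12}(f_j-M_-),\qquad1\le j\le N.
\end{equation}
It is coupled with the feedback conditions
\begin{equation}\label{feedback}
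\alpha=\mathrm{Pr}_\cU\big(\alpha+\bJ-\bJ[F_0]\big),\qquad\lambda=\mathrm{Pr}_{[0,\lambda_0]}\big(\lambda+\eta_0-\cR[F_{N/2}]\big),
\end{equation}
where $\mathrm{Pr}$ is the Euclidean projection and
\[
\cR[F]:=\Sigma[F]+\alpha_-\cdot\bJ[F]-X(\alpha_-).
\]
Note that $\cR[F]=\Sigma[F]-\Sigma_-$ when $\bJ[F]=\bJ$.

The construction has four steps. In the first, we solve the discrete problem.

\begin{proposition}\label{prop1}
The system \eqref{scheme}--\eqref{feedback} has a solution with $f_j\in H^1$ axisymmetric and $0\le f_j\le1$. For each $m$, $\int\vv^mf_j\le C(m,N)$, uniformly in $\delta$.
\end{proposition}

In the second, we show that the feedback conditions do what they were designed for.

\begin{proposition}\label{prop2}
Let $N$ be large and $\delta\le\delta_0(N)$. Then $f_1,\dots,f_N$ are admissible, and
\begin{gather*}
|\bJ[F_j]-\bJ|\le\frac1N,\qquad\Sigma_--\frac1N\le\Sigma[F_j]\le C,\qquad\tau\sum_{j=1}^ND[f_j]\le C,\\
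\Sigma[F_i]-\frac1N\le\Sigma_-+\eta_0\le\Sigma[F_j]+\frac1N\qquad\text{for }i\le\frac N2\le j.
\end{gather*}
The constants $C_0$ and $C$ do not depend on $\tau,N,\delta$.
\end{proposition}

The third step is the central estimate.

\begin{proposition}\label{prop3}
In the setting of Proposition \ref{prop2}, there are $R_0$ and $C_m$, independent of $\tau,N,\delta,j$, such that
\begin{equation}\label{uniform}
\int\vv^mf_j\le C_m\quad\text{for all }m,\qquad\int_{B_{R_0}}f_j(1-f_j)\ge\frac1{R_0}.
\end{equation}
\end{proposition}

In the fourth step, we pass to the limit.

\begin{proposition}\label{prop4}
There is an axisymmetric weak solution $f:\R\times\R^3\to[0,1]$ to \eqref{steady} with $\nabla f\in L^2_{loc}$. For almost every $x$, $f(x)$ satisfies \eqref{uniform} and $\bJ[f(x)]=\bJ$. Moreover,
\begin{equation}\label{phase}
\Sigma[f(x)]\le\Sigma_-+\eta_0\le\Sigma[f(x')]\qquad\text{for almost all }x<0<x'.
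\end{equation}
\end{proposition}

We shall twice use the following summation by parts, valid for any weights $\psi_0,\dots,\psi_{N+1}$:
\begin{equation}\label{sbp}
\sum_{j=1}^N\int v_1(F_j-F_{j-1})\psi_j=\sum_{j=0}^N\int v_1F_j(\psi_j-\psi_{j+1})+\int v_1F_N\psi_{N+1}-\int v_1F_0\psi_0.
\end{equation}
Suppose that the weights are of the form \eqref{weights}. Then the last two terms are bounded below by $-C(k)$, because the outgoing particles contribute with a positive sign. Moreover, \eqref{hess} gives $\Delta\psi\lesssim\Phi/|v|^2$, so
\begin{equation}\label{deltaterms}
\int\big(f_j\Delta\psi-\vv^{12}(f_j-M_-)\psi\big)\le C(k)\Phi(1).
\end{equation}

\subsection{Step 1: Solutions to the discrete problem}

\begin{proof}[Proof of Proposition \ref{prop1}]
The linearization and truncation follow \cite[Section 3]{GGZ}. Let $\mathcal C_B\subset(L^2)^N$ be the closed convex set of axisymmetric $(\tilde f_1,\dots,\tilde f_N)$ with $0\le\tilde f_j\le1$ and $\|\tilde f_j\|_{L^2_{12}}\le B$. On this set, $\int\vv^4\tilde f_j$ and $\int\vv^2\tilde f_j^{3/4}$ are bounded. So $L^2$ convergence in $\mathcal C_B$ implies $L^1$ convergence, and $\bJ$ and $\Sigma$ are continuous.

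Given $(\tilde f,\alpha,\lambda)\in\mathcal C_B\times\cU\times[0,\lambda_0]$, the Lax-Milgram theorem gives a unique $f_j\in H^1\cap L^2_{12}$ with
\begin{multline*}
(|v_1|+\tau\delta\vv^{12})f_j-\tau\,\mathrm{div}\big((A[\tilde g_j]+\delta)\nabla f_j\big)\\
=-\tau\,\mathrm{div}\big(\tilde g_j\nabla a[\tilde f_j]\big)+|v_1|\big(\tilde f_{j-1}\one_{v_1>0}+\tilde f_{j+1}\one_{v_1<0}\big)+\tau\delta\vv^{12}M_-.
\end{multline*}
By uniqueness, $f_j$ is axisymmetric. We have $\|\nabla a[\tilde f_j]\|_{L^2}\lesssim\|\tilde f_j\|_{L^{6/5}}\lesssim B^{5/6}$ and $\|\tilde f_j\|_{L^2}\lesssim B^{1/2}$. Testing with $f_j$ gives
\[
\|f_j\|_{H^1}+\|f_j\|_{L^2_{12}}\le C(\tau,\delta)(1+B^{5/6}),
\]
which is at most $B$ if $B$ is large.

We map $(\tilde f,\alpha,\lambda)$ to the truncations $\min(1,(f_j)_+)$, together with the right-hand sides of \eqref{feedback} evaluated on $\tilde f$. This is a continuous map of $\mathcal C_B\times\cU\times[0,\lambda_0]$ into itself. Its image is precompact, since $H^1\cap L^2_{12}$ embeds compactly in $L^2$. By Schauder's theorem, it has a fixed point. At the fixed point, $\tilde g_j$ vanishes where $f_j\notin[0,1]$. Testing with $(f_j)_-$ and $(f_j-1)_+$ then shows that $0\le f_j\le1$. So $f=\tilde f$ solves \eqref{scheme}--\eqref{feedback}.

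The coefficients $A[g_j]$, $\nabla a[g_j]$ and $\nabla a[f_j]$ are bounded. Testing \eqref{scheme} with cutoffs of $\vv^m$ bounds the moment of order $m+12$ in terms of those of order $m+1$. Hence all moments are finite.

For a bound uniform in $\delta$, we test with \eqref{weights}, taking $y=0$ and $\theta=-j/(N+1)$. By Lemma \ref{lem_K} and $g\le1$,
\[
\int Q(f_j)\psi_j\lesssim\int_\cN f_j|v|^{k-2}\int_{|w|\le\Lambda|v|}\frac{dw}{|z|}\,dv\lesssim\int_\cN f_j|v|^k.
\]
With \eqref{sbp} and \eqref{deltaterms}, we obtain
\[
\frac1{N+1}\sum_{j=0}^N\int v_1^2|v|^{k-1}F_j\le C(k,N)+C(k)\sum_{j=1}^N\int_\cN f_j|v|^k.
\]
On $\cN$ we have $v_1^2|v|^{k-1}\gtrsim|v|^{k+1}$, so the last term is absorbed up to a constant. Finally, splitting at $|v_1|=\vv^{-m-3}$ shows that, for $0\le f\le1$,
\begin{equation}\label{fromflux}
\int\vv^mf\lesssim_m1+\int v_1^2|v|^{3m+6}f.
\end{equation}
This concludes the proof.
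\end{proof}

\subsection{Step 2: Fluxes and entropy}

\begin{proof}[Proof of Proposition \ref{prop2}]
Here $O(\delta)$ may depend on $N$. Testing \eqref{scheme} with $\Psi$ gives $\bJ[F_j]=\bJ[F_0]+O(\delta)$.

Next we test with $s_\eta'(f_j)=-h_\eta(f_j)$. By concavity, for both signs of $v_1$,
\[
v_1(F_j-F_{j-1})\,s_\eta'(f_j)\le v_1\big(s_\eta(F_j)-s_\eta(F_{j-1})\big).
\]
The term $\delta\Delta f_j$ has a favorable sign. For the damping term we use $(f_j-M_-)h_\eta(f_j)\ge(f_j-M_-)h_\eta(M_-)$ and $|h_\eta(M_-)|\lesssim\vv^2$. Letting $\eta\to0$ with Lemma \ref{lem_D}, we get
\begin{equation}\label{Hdisc}
\Sigma[F_j]-\Sigma[F_{j-1}]\ge\tau D[f_j]-O(\delta).
\end{equation}
Therefore $j\mapsto\cR[F_j]$ is nondecreasing, up to $O(\delta)$.

We have $F_0=M_\alpha$ for $v_1>0$, and $F_N=M_{\beta_\lambda}$ for $v_1<0$. So \eqref{legendre} gives
\begin{equation}\label{DG}
\Sigma[F_0]\ge X(\alpha)-\alpha\cdot\bJ[F_0],\qquad\Sigma[F_N]\le X(\beta_\lambda)-\beta_\lambda\cdot\bJ[F_N].
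\end{equation}
The first condition in \eqref{feedback} says that $\bJ-\bJ[F_0]=\nu(\alpha-\alpha_-)$ for some $\nu\ge0$, with $\nu=0$ unless $\alpha\in\partial\cU$. Hence
\begin{equation}\label{R0}
\cR[F_0]\ge G(\alpha)-\Sigma_-+\nu|\alpha-\alpha_-|^2\ge G(\alpha)-\Sigma_-.
\end{equation}
We now show that, for small $\delta$, none of the constraints in \eqref{feedback} is active.
\begin{itemize}
\item If $\lambda=0$, then \eqref{feedback} gives $\cR[F_{N/2}]\ge\eta_0$, while \eqref{DG} gives $\cR[F_N]\le0$. This contradicts the monotonicity of $\cR$. So $\lambda>0$, and thus $\cR[F_{N/2}]\le\eta_0$.
\item It follows that $\cR[F_0]<2\eta_0$. By \eqref{R0} and \eqref{ball}, $\alpha\notin\partial\cU$. So $\bJ[F_0]=\bJ$.
\item It follows that $\int v_1^2F_N\le P+1$. By \eqref{lambda0}, $\lambda<\lambda_0$. So $\cR[F_{N/2}]=\eta_0$.
\end{itemize}
The displayed bounds in the statement now follow from \eqref{ball} and \eqref{Hdisc}--\eqref{R0}. Finally,
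\[
\int v_1^2f_j\le\int v_1^2(F_j+F_{j-1})\le2P+2,\qquad\int|v_1|f_j\ge\int v_1F_j\ge\frac J2,\qquad\int|v_1|s(f_j)\ge\Sigma[F_j]\ge\frac{\Sigma_-}2.
\]
Hence $f_j$ is admissible.
\end{proof}

\subsection{Step 3: Moments independent of the thickness of the slab}

In this step, constants are independent of $\tau,N,\delta$.

\begin{lemma}\label{lem_mom}
We have $\max_jm_4[f_j]\lesssim1$. If $k\ge4$ and $\max_j\sum_VV^{k+8}S_V[f_j]\lesssim1$, then also $\max_j\int v_1^2|v|^{k-1}f_j\lesssim1$.
\end{lemma}
\begin{proof}
Fix $i\in\{0,\dots,N\}$ and a small $\vartheta\in(0,1)$. Let $\Phi_j,W_j,\psi_j$ be given by \eqref{weights} with
\[
y=\vartheta\tau\,|j-i-\tfrac12|,\qquad\theta=1\ \text{ for }j\le i,\qquad\theta=-1\ \text{ for }j>i.
\]
Since $\Phi_i=\Phi_{i+1}\ge|v|^k/4$, the term $j=i$ in \eqref{sbp} is at least $\frac12\int v_1^2|v|^{k-1}F_i$. For $j\ne i$, we have
\[
|v_1||\psi_j-\psi_{j+1}|\lesssim\vartheta\tau|v|\vv^{-33/8}\min(\Phi_j,\Phi_{j+1})\le\vartheta\tau\vv^{-1/8}\min(W_j,W_{j+1}).
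\]
We test \eqref{scheme} with $\tau\psi_j$, sum over $j$, and apply Proposition \ref{prop_key} and \eqref{deltaterms}. This gives
\[
\frac12\int v_1^2|v|^{k-1}F_i\le C+\tau\sum_{j=1}^N\Big[(C\vartheta-c)\int f_jW_j\vv^{-1/8}+C\Phi_j(1)+C\mathcal E_j\Big].
\]
We fix $\vartheta$ so that $C\vartheta\le c$. Then $\tau\sum_j\Phi_j(1)\lesssim1$. Since $f_j\le F_j+F_{j-1}$, the second claim follows from the first choice of $\mathcal E$.

For $k=4$, we use the second choice of $\mathcal E$ and the bound $\tau\sum_jD[f_j]\le C$. The finite number $\bar m=\max_jm_4[f_j]$ then satisfies $\bar m\lesssim(1+\bar m)^{9/10}$, which proves the first claim.
\end{proof}

Next we draw some consequences of the bound on $m_4$. Let $\ell\ge1$. Splitting at $|v_1|=\ell^{-5/3}$ shows that $f_j$ has mass $\lesssim\ell^{1/3}$ on $B_\ell(v_0)\setminus B_\ell(0)$. Summing over dyadic shells, it has mass $\lesssim\ell^{1/3}$ on every ball of radius $\ell$. Hence
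\begin{equation}\label{coefbd}
|A[g_j]|+|\nabla a[f_j]|\lesssim1.
\end{equation}
By Cauchy-Schwarz, $\int_{V\le|v|\le2V}|v_1|g_j\lesssim V^{-3/2}V^{1/6}$. So the first inequality in \eqref{nonsat} remains true when restricted to a fixed ball. This proves the second bound in \eqref{uniform}. By Lemma \ref{lem_A},
\begin{equation}\label{ell}
A[g_j]\gtrsim\vv^{-3}Id.
\end{equation}
These bounds allow a De Giorgi iteration in the cones, where $x$ acts as a time variable.

\begin{lemma}\label{lem_DG}
For every $\mu_0>0$ and every $m$, we have $\max_jS_V[f_j]\lesssim_{\mu_0,m}V^{-m}$.
\end{lemma}
\begin{proof}
We treat the region $v_1>0$; the other one is symmetric. Let $V$ be so large that $f_0\le\frac14$ and $M_-\le\frac14$ for $|v|\ge V/2$. For $n\ge0$, define
\begin{gather*}
\ell_n=\tfrac12-2^{-n-2},\qquad\Omega_n=\big\{\mu>(1-2^{-n-1})\mu_0,\ \ 1-2^{-n-1}<|v|/V<2+2^{-n}\big\},\\
b_n=\max_{1\le j\le N}|\{f_j>\ell_n\}\cap\Omega_n|.
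\end{gather*}
By Lemma \ref{lem_mom}, $b_0\lesssim V^{-5}$. Let $\chi$ be a cutoff supported in $\Omega_n$ and equal to $1$ on $\Omega_{n+1}$, with $|\nabla\chi|\lesssim_n1$. Put $U_j=(f_j-\ell_n)_+$ and $E_j=\int v_1\chi^2U_j^2$, so that $E_0=0$.

We test \eqref{scheme} with $\chi^2U_j$. By convexity, the left-hand side is at least $(E_j-E_{j-1})/2\tau$. The damping term is nonpositive. In the drift term we write $g_j\nabla U_j=\nabla B(U_j)$ with $0\le B(U)\le U$, and integrate by parts using $-\Delta a[f_j]=f_j\le1$. By \eqref{coefbd}, the drift and cutoff terms are $\lesssim_nb_n$. By \eqref{ell} and the Sobolev inequality, the diffusion term controls
\[
V^{-3}\int|\nabla(\chi U_j)|^2\gtrsim V^{-3}b_n^{-2/3}\int\chi^2U_j^2\gtrsim V^{-4}b_n^{-2/3}E_j.
\]
We obtain
\[
E_j-E_{j-1}+c\tau V^{-4}b_n^{-2/3}E_j\le C_n\tau b_n.
\]
By induction on $j$, $E_j\lesssim_nV^4b_n^{5/3}$. Since $v_1\simeq V$ on $\Omega_n$, Chebyshev's inequality gives $b_{n+1}\lesssim_nV^3b_n^{5/3}$. So $b_n\lesssim_nV^{-e_n}$, where $e_0=5$ and $e_{n+1}=\frac53e_n-3$. As $e_0>\frac92$, we have $e_n\to\infty$. Finally, the part of $S_V[f_j]$ with $v_1>0$ is at most $b_n$ for every $n$.
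\end{proof}

\begin{proof}[Proof of Proposition \ref{prop3}]
By Lemma \ref{lem_DG}, the second claim of Lemma \ref{lem_mom} applies for every $k$. We conclude with \eqref{fromflux}.
\end{proof}

\subsection{Step 4: Passage to the limit}

\begin{proof}[Proof of Proposition \ref{prop4}]
Take $\tau=1/n$, $N=2n^2$ and $\delta=\min(\delta_0(N),1/n)$. For $|x|<n$, let $f^n(x)=f_j$ and $F^n(x)=F_j$ when $j-1<x/\tau+N/2\le j$. By Lemma \ref{lem_D} and \eqref{ell},
\[
\int\vv^{-3}|\nabla f_j|^2\lesssim1+D[f_j].
\]
So $\nabla f^n$ is bounded in $L^2_{loc}(\R\times\R^3)$.

Let $\varphi\in C_c^\infty(\{v_1\ne0\})$. By \eqref{scheme} and Proposition \ref{prop3}, the jumps of $x\mapsto\int v_1\varphi f^n\,dv$ are $O(\tau)$. These functions are therefore precompact in $L^\infty_{loc}(\R)$. Combined with the bound on $\nabla f^n$, this gives precompactness of $f^n$ in $L^2_{loc}(\R\times\{v_1\ne0\})$. Since $0\le f^n\le1$ and the moments are bounded, a subsequence converges to some $f$ in $L^1(I\times\R^3;\vv^m\,dv\,dx)$, for every $m$ and every bounded interval $I$.

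The function $F^n$ is obtained from $f^n$ by shifting its part with $v_1<0$ by $\tau$, so it has the same limit. The coefficients $A[g^n]$ and $g^n\nabla a[f^n]$ are bounded and converge in $L^2_{loc}$. Hence we may pass to the limit in the weak form of \eqref{scheme}. Along a further subsequence, $f^n(x)$ and $F^n(x)$ converge to $f(x)$ for almost every $x$, in all weighted $L^1$ norms. The remaining claims follow from Propositions \ref{prop2} and \ref{prop3}.
\end{proof}

\section{Regularity of Weak Solutions}\label{sec_reg}

We use two known interior estimates. Let $\mathcal Q_r=(-r^2,0]\times B_{r^3}\times B_r$. Let $U(t,\mathbf y,w)$ be a bounded weak solution, with $\nabla_wU\in L^2$, of
\[
(\partial_t+w\cdot\nabla_{\mathbf y})U=\mathrm{div}_w(\hat A\nabla_wU)+\hat B\cdot\nabla_wU+\hat S\quad\text{in }\mathcal Q_1,
\]
where $L^{-1}Id\le\hat A\le L\,Id$ and $|\hat B|\le L$.
\begin{itemize}
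\item[(H)] \cite{GIMV} There are $\sigma$ and $C$, depending only on $L$, such that $\|U\|_{C^\sigma(\mathcal Q_{1/2})}\le C(\|U\|_{L^\infty}+\|\hat S\|_{L^\infty})$.
\item[(S)] \cite{DFP,HS} Suppose also that $\hat A$, $\nabla_w\hat A$ and $\hat B$ have $C^\sigma$ norm at most $L$. Then, in $\mathcal Q_{1/2}$, $\nabla_wU$ and $D_w^2U$ are $C^{\sigma/3}$, and $U$ is $C^{2/3}$ in $\mathbf y$. The corresponding norms are at most $C(L,\sigma)(\|U\|_{L^\infty}+\|\hat S\|_{C^\sigma})$.
\end{itemize}

\begin{proposition}\label{prop_reg}
The solution of Proposition \ref{prop4} is smooth, $\vv^m\partial^\gamma_{x,v}f$ is bounded for all $m$ and $\gamma$, and $0<f<1$.
\end{proposition}
\begin{proof}
Write $A=A[g]$. By \eqref{uniform}, $f\le1$ and Lemma \ref{lem_A}, uniformly in $x$,
\begin{equation}\label{twosided}
e\cdot Ae\simeq\vv^{-3}(|e|^2+|e\times v|^2),\qquad|\nabla a[f]|\lesssim\vv^{-2}.
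\end{equation}
For the upper bounds, split the convolutions at $|z|=\vv/2$.

We use the change of variables of \cite{CSS}. Given $(x_0,v_0)$, let $T$ be the symmetric matrix equal to $\brak{v_0}^{-3/2}$ on $v_0$ and to $\brak{v_0}^{-1/2}$ on $v_0^\perp$. Set
\[
U(t,\mathbf y,w)=f\big(x_0+(tv_0+T\mathbf y)_1,\ v_0+Tw\big).
\]
Then $U$ solves the equation above with
\[
\hat A=T^{-1}AT^{-1},\qquad\hat B=-(1-2f)T^{-1}\nabla a[f],\qquad\hat S=fg.
\]
By \eqref{twosided}, $L$ does not depend on $(x_0,v_0)$. So (H) shows that $f$ is H\"older continuous with a fixed exponent, and with a local norm that grows at most polynomially in $v$.

Let $\cX$ be the class of functions $U(x,v)$ for which there is $\sigma>0$ such that $\vv^mU\in C^\sigma(\R\times\R^3)$ for all $m$. A family is bounded in $\cX$ if this holds uniformly, with one $\sigma$. Interpolation with \eqref{uniform} gives $f\in\cX$. Hence $A$, $\nabla A$ and $B:=\nabla a[g]-(1-2f)\nabla a[f]$ are bounded and H\"older continuous, and $f$ solves
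\begin{equation}\label{lin}
v_1\partial_xU=A:D^2U+B\cdot\nabla U+S
\end{equation}
with $U=f$ and $S=fg$.

The rest is a bootstrap, as in \cite{HS,GH}. Let $U,S\in\cX$ satisfy \eqref{lin}, and write $\delta_hU=|h|^{-1/2}(U(\cdot+h,\cdot)-U)$ for $0<|h|\le1$. We apply (S) in the variables above, on cylinders whose radius is a negative power of $\brak{v_0}$. The polynomial losses are absorbed by the decay of $U$ and $S$. We obtain:
\begin{itemize}
\item[(a)] $\nabla U,D^2U\in\cX$, and $U$ is $C^{2/3}$ in $x$ with rapid decay in $v$. By interpolation, $\delta_hU$ is bounded in $\cX$.
\item[(b)] If $\delta_hS$ is bounded in $\cX$, then so are $\delta_h\nabla U$ and $\delta_hD^2U$, and $\partial_xU\in\cX$.
\end{itemize}
To see (b), note that $\delta_hf$ is bounded in $\cX$ by (a). So $\delta_hU$ solves \eqref{lin} with a source that is bounded in $\cX$, and (a) applies to it. In particular, the second differences of $U$ in $x$ are $O(|h|^{7/6})$, which gives $\partial_xU\in\cX$.

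Suppose that the conclusions of (a) and (b) hold for all derivatives $U'$ of $f$ of order less than $n$. Then the derivatives of order $n$ belong to $\cX$. By difference quotients, each of them solves \eqref{lin}. The source is built from derivatives of $f$, $A$ and $B$ of order at most $n$, and from the functions $\nabla U'$ and $D^2U'$. So it lies in $\cX$, and (a) applies to all derivatives of order $n$. Then $\delta_h$ of the source is bounded in $\cX$, and (b) applies as well. By induction, all derivatives of $f$ are in $\cX$.

Both $f$ and $1-f$ are nonnegative solutions of linear equations with principal part $v_1\partial_x-A:D^2$ and bounded coefficients. By the strong maximum principle \cite{Bon}, if either vanishes at $(x_0,v_0)$, then it vanishes on $\{x_0\}\times\R^3$. This contradicts \eqref{uniform}.
\end{proof}

\section{Behavior at infinity}\label{sec_inf}

\begin{proof}[Proof of Theorem \ref{thm_main}]
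Testing \eqref{steady} with $h_\eta(f)$ and using Lemma \ref{lem_D}, we obtain
\begin{equation}\label{Hthm}
\Sigma[f(x')]-\Sigma[f(x)]=\int_x^{x'}D[f(t)]\,dt.
\end{equation}
So $\Sigma[f(x)]$ is nondecreasing. It is also bounded, so it has limits at $\pm\infty$.

Let $x_n\to\pm\infty$. By Proposition \ref{prop_reg}, a subsequence of $f(\cdot+x_n,\cdot)$ converges to a solution $f_\infty$ of \eqref{steady}, locally uniformly in $x$ with values in the Schwartz space. The limit satisfies the same bounds as $f$, so $0<f_\infty<1$ and \eqref{Hthm} holds for it. Its entropy flux is constant, so $D[f_\infty]=0$.

Thus $\xi=\nabla\log\frac{f_\infty}{1-f_\infty}$ satisfies $z\times(\xi-\xi_*)=0$. It is classical that this forces $\xi=b+\lambda v$, with $b\in\R^3$ and $\lambda\in\R$; see, for instance, \cite{DV}. Hence $f_\infty(0)$ is an axisymmetric Fermi-Dirac distribution with fluxes $\bJ$.

If $x_n\to+\infty$, then \eqref{phase} gives $\Sigma[f_\infty]\ge\Sigma_-+\eta_0$. So $f_\infty(0)\ne M_-$, which means that $M_+$ exists and $f_\infty(0)=M_+$. By the choice of $\eta_0$, $\Sigma[M_+]>\Sigma_-+\eta_0$. If $x_n\to-\infty$, then \eqref{phase} gives $\Sigma[f_\infty]\le\Sigma_-+\eta_0$, and so $f_\infty(0)=M_-$. The limits do not depend on the sequence, and the theorem is proved.
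\end{proof}

We write $M_\pm=M_{\alpha_\pm}$ and $\Sigma_\pm=\Sigma[M_\pm]=G(\alpha_\pm)$.

\begin{lemma}\label{lem_EEP}
For every $\eta\in(0,\frac14)$, and for $\pm x$ large,
\[
\|f(x)-M_\pm\|_{L^1}^2+|\Sigma[f(x)]-\Sigma_\pm|\lesssim_\eta D[f(x)]^{1-2\eta}.
\]
\end{lemma}
\begin{proof}
For large $|x|$, we have $\sup_vf\le1-c$, and $g\ge c$ on $B_1$. Let $\varphi=f/(1-f)$ and $\xi=\nabla\log\varphi$. Then $\varphi\simeq f\simeq g$, and
\[
D=\frac1{16\pi}\iint gg_*\frac{|z\times(\xi-\xi_*)|^2}{|z|^3}.
\]
We have $\int_{B_1}|z\times e|^2dw\gtrsim|e|^2$ for every $v$. So the form $\iint_{B_1\times B_1}|z\times(\xi-\xi_*)|^2$ on $L^2(B_1)$ is a coercive form plus one of finite rank. Its kernel consists of the fields $b+\lambda v$. If $\ell$ is the orthogonal projection of $\xi$ onto this kernel, then $\|\xi-\ell\|^2_{L^2(B_1)}\lesssim D$. For any $v\in\R^3$, it follows that
\[
|\xi(v)-\ell(v)|^2\lesssim\int_{B_1}|z\times(\xi-\xi_*)|^2\,dw+\vv^2D,
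\]
and hence $\int\vv^{-3}\varphi|\xi-\ell|^2\lesssim D$.

Since $f\ge0$, we have $|\nabla f|^2\lesssim f\,(f+\sup_{B_1(v)}|D^2f|)$. So $\varphi|\xi-\ell|^2$ decays rapidly in $v$, uniformly in $x$. By H\"older's inequality,
\[
\int\varphi|\xi-\ell|^2\lesssim D^{1-\eta}.
\]

By axisymmetry, $\ell=\nabla(\alpha\cdot\Psi)$ for some $\alpha$. We choose $\alpha_1$ so that $\varphi_\alpha:=e^{\alpha\cdot\Psi}$ has the same mass as $\varphi$. Then $\alpha\to\alpha_\pm$ as $x\to\pm\infty$. A direct computation gives
\[
\varphi\log\frac\varphi{\varphi_\alpha}-\varphi+\varphi_\alpha=(1+\varphi)H(f|M_\alpha)+\Big[(1+\varphi)\log\frac{1+\varphi}{1+\varphi_\alpha}-\varphi+\varphi_\alpha\Big]\ge H(f|M_\alpha).
\]
So the Gaussian logarithmic Sobolev inequality \cite{Gro} yields $\int H(f|M_\alpha)\lesssim D^{1-\eta}$. We also have
\[
H(f|M_\alpha)\lesssim\vv^2(f+M_\alpha),\qquad(f-M_\alpha)^2\lesssim(f+M_\alpha)H(f|M_\alpha).
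\]
Therefore
\[
\int\vv H(f|M_\alpha)+\Big(\int\vv^3|f-M_\alpha|\Big)^2\lesssim D^{1-2\eta}.
\]
In particular, $|\nabla G(\alpha)|^2=|\bJ[M_\alpha]-\bJ[f]|^2\lesssim D^{1-2\eta}$. By Lemma \ref{lem_G} and \eqref{RH}, $\alpha_\pm$ are nondegenerate critical points of $G$. Hence
\[
|\alpha-\alpha_\pm|^2+|G(\alpha)-\Sigma_\pm|\lesssim D^{1-2\eta}.
\]
We conclude with \eqref{legendre}, which reads $\Sigma[f]=G(\alpha)-\int v_1H(f|M_\alpha)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_decay}]
We treat $x\to+\infty$; the other end is identical. By \eqref{Hthm} and Lemma \ref{lem_EEP}, the function $Z(x)=\Sigma_+-\Sigma[f(x)]\ge0$ satisfies $Z'\le-cZ^{1/(1-2\eta)}$ for large $x$. As $\eta$ is arbitrary, $Z(x)\lesssim_mx^{-m}$ for every $m$. Since $\int_x^{x+1}D[f]\le Z(x)$, Lemma \ref{lem_EEP} and H\"older's inequality show that $\|f-M_+\|_{L^1((x,x+1)\times\R^3)}$ also decays faster than any power of $x$. Interpolating with the bounds of Proposition \ref{prop_reg} completes the proof.
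\end{proof}

\begin{thebibliography}{99}

\bibitem{ABN} D. Albritton, J. Bedrossian, and M. Novack. Kinetic shock profiles for the Landau equation. \emph{Ars Inven. Anal.}, Paper No. 1, 2026.

\bibitem{AN} L. Arkeryd and A. Nouri. $L^1$ solutions to the stationary Boltzmann equation in a slab. \emph{Ann. Fac. Sci. Toulouse Math.}, 9, 2000.

\bibitem{BCS} N. Ben Abdallah, H. Chaker, and C. Schmeiser. The high field asymptotics for a fermionic Boltzmann equation: entropy solutions and kinetic shock profiles. \emph{J. Hyperbolic Differ. Equ.}, 4, 2007.

\bibitem{Bon} J.-M. Bony. Principe du maximum, in\'egalit\'e de Harnack et unicit\'e du probl\`eme de Cauchy pour les op\'erateurs elliptiques d\'eg\'en\'er\'es. \emph{Ann. Inst. Fourier}, 19, 1969.

\bibitem{Bor} T. Borsoni. Extending Cercignani's conjecture results from Boltzmann to Boltzmann-Fermi-Dirac equation. \emph{J. Stat. Phys.}, 191, 2024.

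\bibitem{Caf} R. E. Caflisch. Navier-Stokes and Boltzmann shock profiles for a model of gas dynamics. \emph{Comm. Pure Appl. Math.}, 32, 1979.

\bibitem{CN} R. E. Caflisch and B. Nicolaenko. Shock profile solutions of the Boltzmann equation. \emph{Comm. Math. Phys.}, 86, 1982.

\bibitem{CSS} S. Cameron, L. Silvestre, and S. Snelson. Global a priori estimates for the inhomogeneous Landau equation with moderately soft potentials. \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire}, 35, 2018.

\bibitem{Des} L. Desvillettes. Entropy dissipation estimates for the Landau equation in the Coulomb case and applications. \emph{J. Funct. Anal.}, 269, 2015.

\bibitem{DV} L. Desvillettes and C. Villani. On the spatially homogeneous Landau equation for hard potentials. II. H-theorem and applications. \emph{Comm. Partial Differential Equations}, 25, 2000.

\bibitem{DFP} M. Di Francesco and S. Polidoro. Schauder estimates, Harnack inequality and Gaussian lower bound for Kolmogorov-type operators in non-divergence form. \emph{Adv. Differential Equations}, 11, 2006.

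\bibitem{DLZ} R. Duan, Z. Li, and Z. Zhang. Shock profiles for the cutoff Boltzmann equation of a binary gas mixture. arXiv:2608.23056, 2026.

\bibitem{Gil} D. Gilbarg. The existence and limit behavior of the one-dimensional shock layer. \emph{Amer. J. Math.}, 73, 1951.

\bibitem{GGZ} W. Golding, M. P. Gualdani, and N. Zamponi. Existence of smooth solutions to the Landau-Fermi-Dirac equation with Coulomb potential. \emph{Commun. Math. Sci.}, 20, 2022. arXiv:2107.10463.

\bibitem{GH} W. Golding and C. Henderson. Global smooth solutions to the inhomogeneous Landau-Fermi-Dirac equation. arXiv:2608.31071, 2026.

\bibitem{Gol} F. Golse. Shock profiles for the Perthame-Tadmor kinetic model. \emph{Comm. Partial Differential Equations}, 23, 1998.

\bibitem{GIMV} F. Golse, C. Imbert, C. Mouhot, and A. F. Vasseur. Harnack inequality for kinetic Fokker-Planck equations with rough coefficients and application to the Landau equation. \emph{Ann. Sc. Norm. Super. Pisa Cl. Sci.}, 19, 2019.

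\bibitem{Gro} L. Gross. Logarithmic Sobolev inequalities. \emph{Amer. J. Math.}, 97, 1975.

\bibitem{GS} N. Guillen and L. Silvestre. The Landau equation does not blow up. \emph{Acta Math.}, 234, 2025.

\bibitem{HS} C. Henderson and S. Snelson. $C^\infty$ smoothing for weak solutions of the inhomogeneous Landau equation. \emph{Arch. Ration. Mech. Anal.}, 236, 2020.

\bibitem{LY} T.-P. Liu and S.-H. Yu. Boltzmann equation: micro-macro decompositions and positivity of shock profiles. \emph{Comm. Math. Phys.}, 246, 2004.

\bibitem{MZ} G. M\'etivier and K. Zumbrun. Existence and sharp localization in velocity of small-amplitude Boltzmann shocks. \emph{Kinet. Relat. Models}, 2, 2009.

\bibitem{Moc} M. S. Mock. Systems of conservation laws of mixed type. \emph{J. Differential Equations}, 37, 1980.

\bibitem{NT} B. Nicolaenko and J. K. Thurber. Weak shock and bifurcating solutions of the non-linear Boltzmann equation. \emph{J. M\'ecanique}, 14, 1975.

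\bibitem{Pov} A. Ya. Povzner. On the Boltzmann equation in the kinetic theory of gases. \emph{Mat. Sb.}, 58, 1962.

\bibitem{Sam} P. Sampaio. Global solutions to the Landau-Fermi-Dirac equation. arXiv:2410.12681, 2024.

\bibitem{Wyn} D. Wynter. Shock profiles for the non-cutoff Boltzmann equation with hard potentials. arXiv:2411.00971, 2024.

\end{thebibliography}

\end{document}
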